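# The Borel local lemma on the 2-shift of an amenable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lovász Local Lemma, with a polynomial criterion, has Borel solutions over every Borel action of every countable amenable group. No hypothesis on growth, Følner function or asymptotic dimension is needed. It follows that every free Borel action of such a group maps equivariantly into every subshift of finite type satisfying the criterion. It also follows that the triangle-free Schreier graphs of these actions have Borel chromatic number $O(\Delta/\log\Delta)$. Both statements fail for free groups. The main tool is a partition theorem: a hypergraph over the action with edge sizes and degrees at most $\Delta$ can be cut into finite pieces so that each edge meets at most $\Delta^{4/5+o(1)}$ of them.

## 1. Introduction

Let $G$ be a countably infinite group. Seward and Tucker-Drob [ST16] proved that every free Borel action of $G$ has an equivariant Borel map into $\mathrm{Free}(2^G)$, the free part of the 2-shift. So a local problem with a Borel solution on $\mathrm{Free}(2^G)$ has one over every free action. It remains to determine which problems these are. In finite combinatorics, the most general tool for solving local problems is the Lovász Local Lemma. We show that this tool is available in the Borel setting whenever $G$ is amenable.

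Fix a Borel action of $G$ on a standard Borel space $X$. A Borel graph is **bounded over $X$** if there are a Borel map $\pi$ from its vertices to $X$, with fibers of bounded size, and a finite $S\subseteq G$ such that $\pi(u)\in S\cdot\pi(v)$ for every edge $uv$. Schreier graphs are the basic example.

A **system** is such a graph $\mathcal I$ together with a Borel bipartition into a set $V$ of **variables** and a set $C$ of **constraints**. We write $N(c)$ for the set of variables adjacent to $c$.

An **instance** consists of a system, a finite set $Q$, and forbidden sets $B_c\subseteq Q^{N(c)}$ depending on $c\in C$ in a Borel way. A **solution** is a map $V\to Q$ whose restriction to each $N(c)$ lies outside $B_c$. Throughout, $p$ is an upper bound for the uniform probabilities of the sets $B_c$. The number $D\ge1$ is an upper bound for how many other constraints share a variable with a given one.

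**Theorem 1.1.** *Let $G$ be a countable amenable group acting in a Borel way on $X$, and let $\mathcal I$ be a system.*

1. *Every instance on $\mathcal I$ with $p\,(eD)^{32}<1$ has a Borel solution.*

2. *If all degrees in $\mathcal I$ are at most $\Delta$, where $\Delta\ge1$, then there is a Borel partition of $V$ into sets of bounded size such that every $N(c)$ meets at most*
$$\Delta^{4/5}(\log_2\Delta+143)$$
*of them.*

3. *Suppose every variable has degree at most $K$. Let $a$ be a Borel function from the edges of $\mathcal I$ to $[-1,1]$, and let $x:V\to[0,1]$ be Borel. Then there is a Borel $y:V\to\{0,1\}$ such that, for all $c\in C$,*
$$\Big|\sum_{v\in N(c)}a(v,c)\big(y(v)-x(v)\big)\Big|\le 3K.$$

Some hypothesis on $G$ is necessary. On $\mathrm{Free}(2^{\mathbb F_2})$, with $\mathbb F_2=\langle s,t\rangle$, ask for a 0–1 labeling with a 1 among any $n$ consecutive points of an $s$-orbit and a 0 among any $n$ consecutive points of a $t$-orbit. Here $p=2^{-n}$ and $D=O(n^2)$. By Marks's determinacy theorem [Ma16] and [ST16], there is no Borel solution. Hyperfiniteness alone does not rescue the local lemma either [CJMST20].

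Borel local lemmas were previously known under geometric hypotheses. Csóka, Grabowski, Máthé, Pikhurko and Tyros [CGMPT] treated subexponential growth, and Bernshteyn and Yu [BY] allowed slow exponential growth. Bernshteyn and Weilacher [BW] proved the analogue of (1) for graphs of finite asymptotic separation index. That hypothesis holds for many amenable groups [CJMST23]. It is not known for all of them, and it is closely tied to Weiss's question of whether Borel actions of amenable groups are hyperfinite; see [GMRS26]. For arbitrary groups one must either assume an exponential criterion [Be23b] or discard a null or meager set [Be23a].

The closest result we know that covers all amenable groups is the theorem of Elek and Timár on Borel almost finiteness [ET26]. The matching claim in §3.4 may be obtainable by their methods, and we claim no priority for it.

Theorem 1.1 does not answer Weiss's question. We also do not reach the classical criterion $ep(D+1)\le1$, and we do not know whether (1) fails for every nonamenable group.

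Applications are given in §2. Statements (3) and (2) are proved, in that order, in §3. Statement (1) is deduced from (2) in §4.

## 2. Consequences of Theorem 1.1

In this section $G$ is amenable and acts freely on $X$.

### 2.1. Equivariant maps to subshifts

We use the left shift $(g\cdot w)(h)=w(g^{-1}h)$ on $k^G$. For a finite $W\subseteq G$ and $\mathcal F\subseteq k^W$, let $Y_{\mathcal F}$ be the set of $w\in k^G$ none of whose translates restricts on $W$ to a member of $\mathcal F$.

**Corollary 2.1.** *If $|\mathcal F|\,k^{-|W|}<(e|W|^2)^{-32}$, then there is an equivariant Borel map $X\to Y_{\mathcal F}$.*

*Proof.* Use one copy of $X$ for the variables and another for the constraints. The constraint at $x$ forbids the pattern $h\mapsto\sigma(h^{-1}\cdot x)$, $h\in W$, from lying in $\mathcal F$. We may take $D=|W|^2$. If $\sigma$ is a Borel solution, put $f(x)(h)=\sigma(h^{-1}\cdot x)$ for all $h\in G$. ∎

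### 2.2. Borel chromatic numbers

Let $S\subseteq G\setminus\{1\}$ be finite and symmetric, let $\Delta=|S|$, and let $\mathcal G_X$ be the Schreier graph. For a free group with its standard generators, the Borel chromatic number on $\mathrm{Free}(2^G)$ is $\Delta+1$, although the graph is acyclic [Ma16, ST16]. Amenable groups behave differently.

**Corollary 2.2.** *For each $\varepsilon>0$ there is $\Delta_0$, independent of $G$, such that if $\Delta\ge\Delta_0$ and $\mathcal G_X$ is triangle-free, then $\chi_B(\mathcal G_X)\le(4+\varepsilon)\Delta/\ln\Delta$.*

*Proof.* For fixed large $\Delta$, a randomized LOCAL algorithm finds such a coloring of any $n$-vertex triangle-free graph of degree at most $\Delta$ in $o(\log n)$ rounds, with failure probability at most $1/n$. This is the algorithm of Pettie and Su [PS15, CPS17], with its local lemma steps carried out by Theorem 4.3 below; see [Be23a].

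The reduction in §4.2 turns this algorithm into an instance with $p=O(1/n)$ and $D=n^{o(1)}$ whose solutions give proper colorings. Apply Theorem 1.1(1) with $n$ large. ∎

**Corollary 2.3.** *If $G$ is torsion-free, then $\mathcal G_X$ has a Borel proper edge coloring with $\Delta+1$ colors.*

*Proof.* Label the edges with elements of $\{1,\dots,2\Delta\}$. Call an edge *selected* if it has label 1 and no adjacent edge does. Under uniform labels this has probability at least $1/(2e\Delta)$.

For $x\in X$ and $s\in S$, require that some edge of the path $x,s\cdot x,\dots,s^n\cdot x$ be selected. At least $n/(4\Delta^2)$ of these edges are selected independently of one another. So $p$ decays exponentially in $n$, while $D=O(n^2)$. For large $n$ there is therefore a Borel solution.

The selected edges form a matching, which receives one color. For each pair $\{s,s^{-1}\}$, the remaining $s$-edges form finite paths, which receive two colors. ∎

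The bound is attained for $G=\mathbb Z$.

### 2.3. Pointwise equidistribution

The following is a Borel version, for all amenable groups, of Bernshteyn's pointwise Abért–Weiss theorem [Be20]. The averaging set need not be a Følner set.

**Corollary 2.4.** *Let $W\subseteq G$ be finite and let $\varepsilon>0$. For every sufficiently large finite $F\subseteq G$ there is an equivariant Borel map $f:X\to2^G$ such that, for all $x\in X$ and $u\in2^W$,*
$$\left|\frac{|\{g\in F: f(g\cdot x)|_W=u\}|}{|F|}-2^{-|W|}\right|<\varepsilon .$$

*Proof.* Put $f(x)(h)=\sigma(h^{-1}\cdot x)$, and regard the displayed inequalities at $x$ as one constraint on $\sigma$. McDiarmid's inequality gives $p\le2^{|W|+1}\exp(-2\varepsilon^2|F|/|W|^2)$. We may take $D=(|W||F|)^2$. Apply Theorem 1.1(1). ∎

## 3. Proof of Theorem 1.1(2) and (3)

### 3.1. Preliminary Borel combinatorics

**Lemma 3.1** ([KST99]). *A Borel graph of bounded degree has a Borel proper coloring with finitely many colors, and it has a Borel maximal independent set.*

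**Lemma 3.2** (the local lemma [EL75]). *Consider finitely many events determined by independent random variables. Suppose each has probability at most $q$ and shares variables with at most $m$ others. If $eq(m+1)\le1$, then with positive probability none of them occurs.*

Amenability enters only through the next lemma.

**Lemma 3.3.** *Let $\mathcal I$ be bounded over $X$ and let $\delta>0$. There are Borel equivalence relations $R_1,\dots,R_N$ on the vertices of $\mathcal I$, with classes of bounded size, such that every vertex is $R_i$-equivalent to all of its neighbors for at least $(1-\delta)N$ indices $i$.*

*Proof.* Let $\pi$ and $S$ witness boundedness, with $1\in S$. It suffices to find such relations on $X$, with $S\cdot x$ as the neighborhood of $x$, and pull them back along $\pi$.

Choose a finite nonempty $F\subseteq G$ with $\sum_{s\in S}|Fs\mathbin\triangle F|\le\delta|F|$, and let
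$$P_x=\{(z,j)\in X\times\mathbb N:1\le j\le|\{g\in F:g\cdot x=z\}|\}.$$
Then $|P_x|=|F|$ and $|P_x\mathbin\triangle P_{s\cdot x}|\le|F\mathbin\triangle Fs|$. Let $U_x$ and $I_x$ be the union and the intersection of the sets $P_{s\cdot x}$, $s\in S$. Then $|U_x\setminus I_x|\le\delta|F|\le\delta|U_x|$.

By Lemma 3.1, we can color the pairs $(z,j)$ with finitely many colors so that each $U_x$ is colored injectively. For each linear ordering of the colors, declare $x$ and $x'$ equivalent if $P_x$ and $P_{x'}$ have the same first element. Each class lies in a set $F^{-1}\cdot z$.

All of $S\cdot x$ lies in one class whenever the first element of $U_x$ belongs to $I_x$. This happens for a proportion $|I_x|/|U_x|\ge1-\delta$ of the orderings. ∎

### 3.2. Notation

Given relations as in Lemma 3.3, a vertex is **$i$-padded** if it is $R_i$-equivalent to all of its neighbors. An **$i$-tile** is the set of variables in an $R_i$-class. A **tile** is an $i$-tile for some $i$. Distances and the balls $B_r(\cdot)$ are taken in $\mathcal I$.

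We fix a Borel linear order on the vertices. Whenever we choose among finitely many objects attached to a finite set, we take the first in the induced order. Null vectors of matrices are chosen by Gaussian elimination. All the constructions below are then Borel.

### 3.3. Outline of the construction

The size of the tiles is governed by the Følner function of $G$, over which we have no control. No estimate may depend on it. What we can use is that the same tiles work for every subgraph.

The proofs of (3) and (2) follow a common pattern. We first perform some operation inside tiles until it can no longer be performed. We then average the resulting obstructions over $R_1,\dots,R_N$. The average shows how each unfinished variable can be released from some of its constraints, at a small cost to each constraint.

For (3), the operation is the linear algebra step of Beck and Fiala [BF81]. The release combines the forest rounding of [LST90] with the orientation of an amenable forest by averaging, as in [NV25].

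For (2), the operation forms a cluster that contains either no variables or many variables of most constraints. Exceptions cannot be avoided, so we offer each variable several clusters. Doubling weights, as in [Wl92], ensures that no edge is exceptional for many of them. Statement (3) then selects one cluster for each variable.

### 3.4. Rounding

*Proof of Theorem 1.1(3).* We may assume that $K$ is an integer. Let $\Delta\ge1$ bound all degrees, and apply Lemma 3.3 with $\delta=1/(10\Delta)$.

**Claim.** *Let $\mathcal J\subseteq\mathcal I$ be a Borel subgraph and let $V'\subseteq V$ be Borel. Suppose that every $F\subseteq V'$ contained in a tile has at least $|F|$ neighbors in $\mathcal J$. Then there is an at most 3-to-1 Borel map $h:V'\to C$ such that $v\,h(v)$ is always an edge of $\mathcal J$.*

To prove this, use Hall's theorem to match, for each $i$ and each $i$-tile, the members of $V'$ in that tile to distinct $\mathcal J$-neighbors. Average over $i$. This gives nonnegative weights on the edges of $\mathcal J$ with sum 1 at each $v\in V'$. The sum at each constraint is at most $1+\delta\Delta<3/2$.

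Now go through $i=1,\dots,N$. While an $R_i$-class contains a cycle of edges of positive weight, alternately add and subtract a constant around the cycle until one weight vanishes. Vertex sums are preserved and the support shrinks. At the end, the support induces a forest on every class of every $R_i$. Choose a root in each tree of each of these forests.

If $v\in V'$ has an edge of weight at least $1/2$, let $h(v)$ be the other end of such an edge. A constraint is chosen in this way at most twice.

Otherwise $v$ has at least three neighbors in the support. Whenever $v$ is $i$-padded, all but at most one of them are children of $v$ in the $i$-th forest. So one of them is a child of $v$ for at least $\frac23(1-\delta)N>N/2$ indices. Let it be $h(v)$. A constraint has at most one parent in each forest, so it is chosen in this way at most once. This proves the claim.

We now modify $x$ in stages $t=0,1,\dots,K$. Call a variable **floating** if its current value lies in $(0,1)$. Only floating variables will change. At stage $t$ we have a Borel subgraph $\mathcal I_t$, starting with $\mathcal I_0=\mathcal I$, in which each floating variable has degree at most $K-t$.

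Go through $i=1,\dots,N$. Suppose an $i$-tile contains a set $F$ of floating variables with fewer than $|F|$ neighbors in $\mathcal I_t$. Then there is a nonzero vector $z$ supported on $F$ such that
$$\sum_{v:\,vc\in\mathcal I_t}a(v,c)z(v)=0\qquad\text{for all }c.$$
Add the least positive multiple of $z$ that makes some variable of $F$ integral. Repeat within the tile as long as possible. Moves in different $i$-tiles can be made simultaneously, since each preserves all sums over the edges of $\mathcal I_t$.

Afterwards the floating variables satisfy the hypothesis of the claim in $\mathcal I_t$. If $t<K$, obtain $\mathcal I_{t+1}$ by deleting the edges $v\,h(v)$. If $t=K$, the hypothesis applied to singletons shows that no floating variable remains. Let $y$ be the final function.

Each move preserved the sum at $c$ over the edges not yet deleted. Hence the total error at $c$ is the sum, over the deleted edges $vc$, of $a(v,c)$ times the change in the value of $v$ after the deletion. There are at most $3K$ such edges, and each term has absolute value at most 1. ∎

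### 3.5. The construction

*Proof of Theorem 1.1(2).* Let $T$ be the power of 2 with $\Delta^{1/5}\le T<2\Delta^{1/5}$, and let $n=\lceil\Delta^{2/5}\rceil$. Apply Lemma 3.3 with $\delta=1/\Delta$.

We build a Borel family of **clusters**, each contained in a tile, with repetitions allowed. Each variable will join exactly $T$ clusters, and it is **hungry** until it has done so. Every edge is either **live** or **released**, and it carries a weight. Initially all edges are live and have weight 1.

Let $F$ be a set of hungry variables. A constraint is **thin for $F$** if it has fewer than $n$ live edges to $F$. For $v\in F$, let $\theta_F(v)$ be the total weight of the live edges from $v$ to constraints that are thin for $F$. Call $F$ **admissible** if it is nonempty and
$$\theta_F(v)\le\Delta/T\qquad\text{for all }v\in F.$$

We alternate two operations.

**Operation A.** Go through $i=1,\dots,N$. While an $i$-tile has an admissible subset $F$, add $F$ as a cluster and double the weight of every live edge from $F$ to a constraint that is thin for $F$. We say that these edges are **charged** by the cluster.

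Different $i$-tiles do not interfere with one another. During this operation the live edges are fixed, weights increase, and the hungry set decreases. So a set can lose admissibility but cannot gain it. When the operation ends, no tile has an admissible subset.

A variable joins at most $T$ clusters, and each adds at most $\Delta/T$ to the weight at that variable. Thus, throughout the construction,
$$\text{the total weight of all edges at any variable is at most }2\Delta.\tag{3.1}$$

**Operation B.** For each $i$ and each $i$-tile, list the hungry variables of the tile as follows. Start with the set $F$ of all of them. As long as $F$ is nonempty it is not admissible, so we may remove some $v$ with $\theta_F(v)>\Delta/T$. Call a live edge $vc$ **$i$-thin** if $c$ was thin for the current $F$ at the moment when $v$ was removed.

Let $y(v,c)$ be the proportion of indices $i$ for which $vc$ is $i$-thin. Release every live edge with $y(v,c)\ge1/(4T)$.

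We estimate the effect on constraints first. Once $c$ becomes thin during the listing of a tile, fewer than $n$ of its live edges lead to the variables that remain. So $c$ has at most $n-1$ edges that are $i$-thin if it is $i$-padded, and at most $\Delta$ otherwise. Therefore $\sum_vy(v,c)\le n$, and the operation releases at most $4Tn$ edges at $c$.

Next let $v$ be hungry, and write $w$ for the weights. For every $i$, the $i$-thin edges at $v$ have total weight greater than $\Delta/T$. Hence
$$\sum_c w(v,c)\,y(v,c)>\Delta/T.$$
By (3.1), the edges with $y(v,c)<1/(4T)$ contribute at most $\Delta/(2T)$ to this sum. So the operation releases edges at $v$ of total weight greater than $\Delta/(2T)$.

Perform A followed by B, and do this $4T$ times. A variable that was still hungry at the end would have had weight greater than $2\Delta$ released, contradicting (3.1). So every $v$ has joined $T$ clusters $F_1(v),\dots,F_T(v)$. The following statements now hold.

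- (a) Each constraint has at most $16T^2n$ released edges.
- (b) For each $c$, at most $T\Delta/n$ clusters were added for which $c$ was not thin. Indeed, each contains at least $n$ members of $N(c)$, and each member joins $T$ clusters.
- (c) Each $F_j(v)$ charges at most $\Delta/T$ edges at $v$, since all weights are at least 1.
- (d) Each edge is charged at most $\log_2(2\Delta)$ times, by (3.1).

**Selecting one cluster.** We hold a knockout tournament among the $T$ indices of each variable. After $s$ rounds, let $b_s(c)$ be the number of pairs $(v,j)$ such that $j$ survives at $v$ and $F_j(v)$ charged the edge $vc$. By (d), $b_0(c)\le\Delta\log_2(2\Delta)$.

In each round, pair off the surviving indices at every $v$. Form a system whose constraints are $C$ and whose variables are the resulting triples $(v,j,j')$. The coefficient of $(v,j,j')$ at $c$ is
$$\mathbf 1[F_j(v)\text{ charged }vc]-\mathbf 1[F_{j'}(v)\text{ charged }vc],$$
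and there is an edge when this is nonzero. This system is bounded over $X$. By (c), its variables have degree at most $2\Delta/T$.

Apply Theorem 1.1(3) to the constant function $1/2$. Keep $j$ where the rounded value is 1, and keep $j'$ where it is 0. Then
$$b_{s+1}(c)\le\tfrac12b_s(c)+6\Delta/T.$$
After $\log_2T$ rounds a single index $j(v)$ survives at each $v$, and

- (e) for each $c$, at most $(\Delta/T)(\log_2\Delta+13)$ variables $v$ have $vc$ charged by $F_{j(v)}(v)$.

Partition $V$ according to the value of $F_{j(v)}(v)$. This partition is Borel, and its parts are contained in tiles.

Let $v\in N(c)$. If $vc$ was never released and was not charged by $F_{j(v)}(v)$, then that cluster is among those counted in (b). By (a), (b) and (e), the number of parts meeting $N(c)$ is at most
$$16T^2n+\frac{T\Delta}{n}+\frac{\Delta}{T}(\log_2\Delta+13)\le\Delta^{4/5}\big(128+2+\log_2\Delta+13\big).\qquad∎$$

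## 4. The local lemma

### 4.1. An almost polynomial criterion

Fixing variables one cluster at a time, as in [FG17] and [BW], multiplies the probability of a constraint by a controlled factor for each cluster it meets. Combined with Theorem 1.1(2), this alone would require a stretched exponential criterion.

We instead freeze the variables of constraints that become dangerous, as in Beck's method [Bk91]. We use Theorem 1.1(2) to bound the number of disjoint dangerous constraints in a ball. The frozen part is again bounded over $X$, so the power saving can be iterated until that number is an absolute constant.

Fix an integer $\Delta_*\ge3$ such that $\Delta^{4/5}(\log_2\Delta+143)\le\Delta^{9/10}$ for all $\Delta\ge\Delta_*$.

Consider an instance in which all degrees of $\mathcal I$ are at most $d$, where $d\ge16$. Then $|B_r(u)|\le d^{r+1}$ for every vertex $u$. For a partial assignment $\sigma$, let $P_\sigma(c)$ be the probability of $B_c$ when the unassigned variables are chosen uniformly and independently. Call constraints **disjoint** if they share no variable.

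A Borel partial assignment $\sigma$ and a Borel set $Z\subseteq C$ form a **$(q,r,\Delta)$-state** if:

- $P_\sigma(c)\le q$ for every $c\in C$;
- every unassigned variable is within distance 3 of $Z$;
- $|Z\cap B_r(z)|\le\Delta$ for every $z\in Z$.

**Lemma 4.1.** *Let $q>0$, $r\ge8$ and $\Delta\ge\Delta_*$, and put $\lambda=d^{2r+4}$. If there is a $(q,r,\Delta)$-state, then there is a $(\lambda^3q,\ r-8,\ \Delta^{9/10})$-state.*

*Proof.* Let $(\sigma,Z)$ be the given state, let $U$ be its set of unassigned variables, and put $M=\lfloor\Delta^{9/10}\rfloor$.

Form a system on two copies of $Z$ by joining points at distance at most $r$. It is bounded over $X$, and its degrees are at most $\Delta$. By Theorem 1.1(2), there is a Borel partition of $Z$ into sets of bounded size such that $Z\cap B_r(z)$ meets at most $M$ parts for each $z\in Z$.

Attach each variable in $U$ to a point of $Z$ within distance 3, and pull the partition back to $U$. Call the resulting parts **blocks**. They have bounded size, and
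$$\text{for every }z\in Z,\text{ the set }U\cap B_{r-3}(z)\text{ meets at most }M\text{ blocks.}\tag{4.1}$$

For $z\in Z$ and a partial assignment $\tau$, define
$$\Phi_\tau(z)=\sum_{\{c_1,\dots,c_M\}}P_\tau(c_1)\cdots P_\tau(c_M),$$
where the sum is over all sets of $M$ pairwise disjoint constraints in $B_{r-4}(z)$. This depends only on the restriction of $\tau$ to $B_{r-3}(z)$. Initially,
$$\Phi_\sigma(z)\le(d^{r+1}q)^M\le(\lambda q)^M.\tag{4.2}$$

Call the quantities $P_\tau(c)$ and $\Phi_\tau(z)$ **tests**, centered at $c$ and $z$ respectively. If $\tau$ is extended by uniformly random values on a finite set of variables, then the expected new value of each test equals its old value. For $\Phi$ this uses the disjointness of the $c_i$.

By Lemma 3.1, color the blocks with finitely many colors so that distinct blocks of the same color are at distance greater than $2r$. No test depends on two blocks of the same color. We process the colors in order. After each color, declare a constraint **dangerous** if its current probability exceeds $\lambda^2q$, and **freeze** its unassigned variables for the rest of the proof.

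When the color of a block is reached, we assign all its unfrozen variables so that no test increases by a factor greater than $\lambda$. To see that this is possible, assign them at random. By Markov's inequality, a given test increases by more than this factor with probability at most $1/\lambda$. Tests that share a variable have centers within distance $2r$, so each test shares variables with fewer than $2d^{2r+1}$ others. Since $2ed^{2r+1}\le\lambda$, Lemma 3.2 applies.

Let $\sigma'$ be the resulting assignment. The probability of a constraint never changes after it becomes dangerous, and it was at most $\lambda^2q$ one step earlier. Hence $P_{\sigma'}(c)\le\lambda^3q$ for all $c$.

By (4.1), the test $\Phi(z)$ has changed at most $M$ times. With (4.2) this gives
$$\Phi_{\sigma'}(z)\le(\lambda^2q)^M.$$
A set of $M$ pairwise disjoint dangerous constraints in $B_{r-4}(z)$ would contribute strictly more than this. So there is no such set.

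Let $Z'$ be a Borel maximal family of pairwise disjoint dangerous constraints. Every variable left unassigned by $\sigma'$ belongs to a dangerous constraint, and so is within distance 3 of $Z'$.

Finally, let $z'\in Z'$. Its probability has changed, so it has a variable in $U$. It is therefore within distance 4 of some $z\in Z$, and
$$|Z'\cap B_{r-8}(z')|\le|Z'\cap B_{r-4}(z)|<M.$$
Thus $(\sigma',Z')$ is the required state. ∎

**Proposition 4.2.** *There is an absolute constant $A$ with the following property. If all degrees of $\mathcal I$ are at most $d$, where $d\ge16$, and*
$$p\le d^{-A(\ln\ln d)^2},$$
*then the instance has a Borel solution.*

*Proof.* We may assume $p>0$. Let $k=\lceil A_0\ln\ln d\rceil$ and $r=8k+9\Delta_*$. Choose the absolute constant $A_0$ so large that
$$(9/10)^k(r+1)\ln d\le1\qquad\text{for all }d\ge16.$$

Assign the isolated variables arbitrarily and take $Z=C$. This gives a $(p,r,\max\{\Delta_*,d^{r+1}\})$-state. Apply Lemma 4.1 $k$ times, replacing the last parameter by $\Delta_*$ whenever it falls below $\Delta_*$. By the choice of $k$, we obtain a $(q,9\Delta_*,\Delta_*)$-state $(\sigma,Z)$ with
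$$q=p\,d^{3k(2r+4)}.$$
Since $k$ and $r$ are $O(\ln\ln d)$, a sufficiently large $A$ ensures that $eqd^2\le1$.

Consider the subgraph of $\mathcal I$ formed by the unassigned variables and their constraints. Each of its vertices is within distance 4 of $Z$. An infinite component would therefore yield infinitely many points of $Z$, connected by steps of length at most 9. Then some $\Delta_*+1$ of them would lie within distance $9\Delta_*$ of one of their number, which is impossible.

So all components are finite, and Lemma 3.2 extends $\sigma$ to a solution on each of them. A constraint with no unassigned variable is already satisfied, because its probability is at most $q<1$. ∎

### 4.2. The polynomial criterion

The remaining step is a known amplification, due to Chang and Pettie [CP19] and used in the Borel setting by Bernshteyn [Be23a].

A randomized LOCAL algorithm with $T$ rounds computes the output at each vertex from the ball of radius $T$ around it and from independent random bits placed at the vertices of that ball. For an instance, the underlying graph is the **dependency graph**, in which two constraints are adjacent when they share a variable.

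**Theorem 4.3** (Fischer–Ghaffari [FG17]). *Fix $D$. There is a randomized LOCAL algorithm with $T(n)=2^{O(\sqrt{\log\log n})}$ rounds that solves every instance with $n$ constraints, dependency degree at most $D$, and $p(eD)^{32}<1$, with failure probability at most $1/n$.*

*Proof of Theorem 1.1(1).* Take $n$ large, write $T=T(n)$, and run this algorithm on the given Borel instance as though it had $n$ constraints. Each constraint receives an independent random seed, from which its identifier is also drawn. The value of a variable is read from the first constraint containing it. Variables in no constraint are assigned arbitrarily.

Whether $c$ is violated depends only on the seeds within distance $T+1$ of $c$ in the dependency graph. For large $n$, the ball of radius $T+2$ around $c$ has fewer than $n$ constraints. After adding dummy constraints, it becomes a finite instance to which Theorem 4.3 applies, and on which the algorithm behaves in the same way at $c$. So $c$ is violated with probability $O(1/n)$.

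There are only finitely many isomorphism types of these balls, including their orderings and forbidden sets. We may therefore truncate all seeds to a common finite length while keeping the bound $O(1/n)$. The output is then a Borel function of the seeds.

Form a new instance whose variables are the seeds, and in which the constraint at $c$ forbids those seeds that cause $c$ to be violated. It is bounded over $X$, its probabilities are $O(1/n)$, and its degrees are at most $d=\max\{16,(D+1)^{T+1}\}$. Since
$$\ln d\,(\ln\ln d)^2=(\log n)^{o(1)},$$
Proposition 4.2 applies when $n$ is large. It gives a Borel choice of seeds for which the algorithm violates no constraint. The output for these seeds is a Borel solution of the original instance. ∎
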